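\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dn}[1]{\|#1\|_{*}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title{Nearly Ramanujan Sparsifiers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We remove the factor of two from the twice-Ramanujan sparsifiers of Batson, Spielman and Srivastava.

Specifically, we prove that for every $0<\epsilon<1$, every undirected weighted graph $G$ on $n$ vertices has a reweighted subgraph $H$ with at most $2n/\epsilon^2+O(n\log(2/\epsilon))$ edges such that
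\[
(1-\epsilon)\,x^TL_Gx\le x^TL_Hx\le(1+\epsilon)\,x^TL_Gx\qquad\text{for all }x.
\]
Thus average degree $D+O(\log D)$ suffices to approximate any graph as well as the Ramanujan bound for degree $D$ allows for the complete graph.

We also prove that average degree $D$ does not suffice when $D$ is large. The two results determine the worst-case average degree of a spectral sparsifier up to an additive logarithm.
\end{abstract}

\section{Introduction}

How many edges are needed to imitate the Laplacian of a weighted graph $G=(V,E,w)$? We call $H$ a \emph{$\kappa$-approximation} of $G$ if $L_G\preceq L_H\preceq\kappa L_G$. Up to scaling, this is the same as
\begin{equation}\label{eq:approx}
(1-\epsilon)L_G\preceq L_H\preceq(1+\epsilon)L_G,\qquad \kappa=\frac{1+\epsilon}{1-\epsilon}.
\end{equation}
Throughout, $H$ must be a reweighted subgraph of $G$.

The benchmark comes from Ramanujan graphs \cite{LPS,Mar}. A suitably scaled $D$-regular Ramanujan graph is a $\kappa_D$-approximation of the complete graph, where
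\[
\kappa_D=\frac{D+2\sqrt{D-1}}{D-2\sqrt{D-1}}.
\]
In terms of \eqref{eq:approx}, it has $(2+o(1))n/\epsilon^2$ edges as $\epsilon\to0$. Batson, Spielman and Srivastava \cite{BSS} showed that every graph has a $\big(\frac{\sqrt d+1}{\sqrt d-1}\big)^2$-approximation with $\lceil d(n-1)\rceil$ edges. This amounts to $(4+o(1))n/\epsilon^2$ edges, twice the benchmark. We show that the factor of two is unnecessary.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for every $0<\epsilon<1$, every undirected weighted graph $G$ on $n$ vertices has a reweighted subgraph $H$ that satisfies \eqref{eq:approx} and has at most
\[
\frac{2n}{\epsilon^2}+Cn\log\frac2\epsilon
\]
edges. Every vertex has the same weighted degree in $H$ as in $G$.
\end{theorem}

Taking $\epsilon=2\sqrt{D-1}/D$, we find that every graph has a $\kappa_D$-approximation of average degree $D+O(\log D)$, for every $D>2$. The theorem improves on \cite{BSS} for all $\epsilon$ below an absolute constant, which we have not tried to optimize. Unlike \cite{BSS}, we give an existence proof and claim no running time.

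\subsection{The Exact Ramanujan Bound}

One might hope to drop the additive term and obtain a $\kappa_D$-approximation of every graph with $Dn/2$ edges. In Section~\ref{sec:lower} we show that this is impossible.

\begin{theorem}\label{thm:lower}
For every sufficiently large real $D$ there is a connected unweighted graph $G$, on $n$ vertices say, with the following property. If a reweighted subgraph with at most $Dn/2$ edges is a $\kappa$-approximation of $G$, then
\[
\kappa\ \ge\ \kappa_D+(1-o(1))D^{-3/2},
\]
where $o(1)\to0$ as $D\to\infty$.
\end{theorem}

Let $D^*(\epsilon)$ be the least average degree that suffices for \eqref{eq:approx} for all graphs. The two theorems give
\[
\frac4{\epsilon^2}-\frac12-o(1)\ \le\ D^*(\epsilon)\ \le\ \frac4{\epsilon^2}+O\Big(\log\frac2\epsilon\Big),
\]
while the Ramanujan bound corresponds to $4/\epsilon^2-1+o(1)$.

\subsection{Prior Work}

Spectral sparsifiers were defined by Spielman and Teng \cite{ST}, following the cut sparsifiers of Bencz\'ur and Karger \cite{BK}. Spielman and Srivastava \cite{SS} obtained $O(n\log n/\epsilon^2)$ edges, and \cite{BSS} removed the logarithm. Later constructions of size $O(n/\epsilon^2)$ are faster \cite{ALO,LS}, or are based on discrepancy and can obey linear constraints such as degree preservation \cite{RR,LWZ}. To our knowledge, none has improved the constant of \cite{BSS}.

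Srivastava and Trevisan \cite{SrT} used graphs of large girth to prove the lower bound $\kappa\ge1+4/\sqrt D-O(D^{-5/8})$, and asked whether it can be attained asymptotically. They also showed that the bound of \cite{BSS} is optimal for an online problem about vectors, which the algorithm of \cite{BSS} solves. Chen, Shi and Trevisan \cite{CST} weakened the girth assumption. They suggested that the error $2\sqrt2/\sqrt D$ of \cite{BSS} might be reducible to $(2+o(1))/\sqrt D$ for all graphs. Theorem~\ref{thm:main} confirms this. Theorem~\ref{thm:lower} also uses large girth, but needs a much finer error term.

Our proof owes most to the recent algorithms for the Kadison--Singer problem of Ezeunala and Jiang \cite{EJ} and Kathuria \cite{Kat}; see also the work of Song and Yue discussed in \cite{EJ}. These build a potential from Lehner's formula \cite{Leh} for the norm of a free operator. From them we take the idea of holding a matrix-valued reserve for each undecided coordinate, the trace regularizer with its dual matrix, and the search for a direction of negative curvature. Those arguments lose a constant factor. The ingredients that let us avoid this loss are adjustable weights, a reserve that matches the third moment, a dimension count (Lemma~\ref{lem:count}), and a choice of barriers for arbitrary graphs (Section~\ref{sec:graph}).

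\section{Preliminaries}

\subsection{Laplacians and Norms}

Graphs are simple, and $d_u$ denotes the weighted degree of $u$. Orient the edges arbitrarily and put $b_e=\e_u-\e_v$ for $e=uv$, so that $L=\sum_ew_eb_eb_e^T$. The symbol $\sum_{(u,v)}$ denotes a sum over both orientations of every edge. For $y\in\im L$ let $\dn{y}^2=y^TL^+y$. By Cauchy--Schwarz, $|y(u)|\le\sqrt{d_u}\,\dn y$, and for $a_j\ge0$,
\begin{equation}\label{eq:frame}
\sum_ja_jy_jy_j^T\preceq CL\quad\Longrightarrow\quad\Big\|\sum_ja_jx_jy_j\Big\|_*^2\le C\sum_ja_jx_j^2.
\end{equation}

We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ for the operator, Frobenius and trace norms. The map $W\mapsto AWB$ has trace norm $\|A\|_1\|B\|_1$. Hence, for matrices $W_j$ that are orthonormal in the Frobenius inner product,
\begin{equation}\label{eq:nuclear}
\sum_j|\ip{W_j,AW_jB}_F|\le\|A\|_1\|B\|_1.
\end{equation}

\subsection{The Reserve}

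Let $c_+(p)=p(1-p)^2$ and $c_-(p)=p^2(1-p)$. For $0<p<1$ and symmetric matrices with $\Omega\succ\pm B$, define the \emph{reserve}
\[
\cR(p,B,\Omega)=\sum_\pm c_\pm(p)\,B(\Omega\mp B)^{-1}B\ \succeq\ 0 .
\]
It commutes with a simultaneous congruence of $B$ and $\Omega$, and
\begin{equation}\label{eq:scalar}
\cR(p,B,I)=p(1-p)\big(B^2+(1-2p)B^3\big)(I-B^2)^{-1}.
\end{equation}
Shrinking $B$ while keeping $pB$ fixed releases part of the reserve.

\begin{lemma}\label{lem:cap}
For $p<x\le1$,\quad $\frac{d}{dx}\cR(p/x,xB,\Omega)\succeq\frac p4B\Omega^{-1}B$.
\end{lemma}

\begin{proof}
Replacing $(p,B)$ by $(p/x,xB)$ reduces the claim to $x=1$. By congruence and diagonalization we may take $\Omega=1$ and $B=b\in(-1,1)$. With $g_\pm=1/(1\mp b)\ge1/2$, the derivative equals
\[
pb^2\big[(1-p)^2g_+^2+2p(1-p)g_++p^2g_-+p(1-p)g_-(g_--1)\big].
\]
Since $g_-(g_--1)\ge-1/4$, the bracket is at least $\frac14(1-p)^2+\frac34p(1-p)+\frac12p^2\ge\frac14$.
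\end{proof}

\section{The Main Result}

Theorem~\ref{thm:main} rests on the following statement about matrices. It converts sampling probabilities that pass a certain test into a sparse reweighting, with no loss in the norm and only an additive loss in the size.

\begin{theorem}\label{thm:linalg}
Let $A_1,\dots,A_m$ be symmetric matrices of dimension at most $n$ and rank at most three, and let $U\subseteq\R^m$ be a subspace of codimension at most $n$. Let $p_i\in(0,1)$ and $N=\sum_ip_i$. Suppose that for each sign $\varsigma$ there is $\Omega_\varsigma\succ0$ with $\Omega_\varsigma\succ\pm A_i/p_i$ for all $i$ and
\[
\Omega_\varsigma+\sum_i\cR(p_i,\varsigma A_i/p_i,\Omega_\varsigma)\preceq I.
\]
Then there is $s\in\R^m_{\ge0}$ with $s-\one\in U$, $\|\sum_i(s_i-1)A_i\|\le1$, and
\[
|\{i:s_i\ne0\}|\le N+O\big(n\log(2+N/n)+\tr\Omega_+^{-1}+\tr\Omega_-^{-1}\big).
\]
\end{theorem}

The next proposition supplies such probabilities for graphs. Its matrices are regarded as operators on $\im L$.

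\begin{proposition}\label{prop:graph}
Let $\epsilon$ be sufficiently small, and suppose every vertex of $G$ has more than $2/\epsilon^2$ neighbors. There are a Laplacian $L\preceq L_G$ with the same image as $L_G$, vectors $\xi_u\in\im L$, a set $E'\subseteq E$, and $p_e\in(0,1)$ for $e\in E'$, such that
\[
|E\setminus E'|+\sum_{e\in E'}p_e\le\frac{2n}{\epsilon^2}+O(n)
\]
and the following holds. Put $A_e=\frac{w_e}{\epsilon}(b_eb_e^T-\xi_u\xi_u^T-\xi_v\xi_v^T)$ for $e=uv\in E'$. For each sign $\varsigma$ there is $\Omega\succ0$ with $\Omega\succ\pm A_e/p_e$ for all $e\in E'$,
\[
\Omega+\sum_{e\in E'}\cR(p_e,\varsigma A_e/p_e,\Omega)\preceq L,\qquad\text{and}\qquad\tr(L\Omega^{-1})=O(n).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By enlarging $C$ we may assume that $\epsilon$ is small. If a vertex has at most $2/\epsilon^2$ neighbors, keep its edges and sparsify the rest of the graph by induction.

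Otherwise apply Proposition~\ref{prop:graph}. Then apply Theorem~\ref{thm:linalg} to the matrices $L^{-1/2}A_eL^{-1/2}$ on $\im L$, with
\[
U=\Big\{h\in\R^{E'}:\sum_{e\in E',\,e\ni u}w_eh_e=0\text{ for all }u\Big\}.
\]
Let $H$ give weight $s_ew_e$ to each $e\in E'$ and weight $w_e$ to the other edges. It has the required number of edges and the same weighted degrees as $G$. Since $s-\one\in U$, the terms $\xi_u\xi_u^T$ cancel, and $L_H-L_G=\epsilon\sum_{e\in E'}(s_e-1)A_e$. This matrix lies between $-\epsilon L$ and $\epsilon L$, and $L\preceq L_G$.
\end{proof}

\subsection{Intuition for the Proof}

This subsection is heuristic and is not used later.

Suppose we keep $A_i$ with probability $p_i$ and scale it by $1/p_i$. If the errors were freely independent and semicircular, Lehner's formula would bound their sum by $1$ whenever
\[
\Omega+\sum_i(1/p_i-1)A_i\Omega^{-1}A_i\preceq I
\]
for some barrier $\Omega\succ0$. By \eqref{eq:scalar}, the hypothesis of Theorem~\ref{thm:linalg} is this test with a correction for the third moment. For $A_i=v_iv_i^T/\epsilon$ with $\sum v_iv_i^T=I$, the test is passed by $\Omega=I/2$ and $p_i=4\|v_i\|^2/\epsilon^2$. This recovers the constant $4$.

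Graphs offer something more. The matrix $b_eb_e^T$ has two diagonal and two off-diagonal entries, and in a dense regular expander each pair accounts for half of the variance. Preserving degrees costs only $n$ linear constraints and cancels the diagonal half. In a general graph the role of $\e_u$ is played by $\xi_u$, the difference between $\e_u$ and a weighted average of its neighbors.

To realize the free bound, we move the $p_i$ toward $0$ or $1$. A small move costs exactly as much as it releases from the reserve, apart from the effect of readjusting $\Omega$. That effect is governed by an operator of trace norm $O(n)$, so it is negligible on average while far more than $n$ coordinates are undecided. With $M$ undecided coordinates the relative loss is about $n/M$. Summing it over $M$ produces the logarithm.

\subsection{Proof by Minimizing a Potential}

We now prove Theorem~\ref{thm:linalg}. Write $p_i^0$ for the given probabilities, and replace each $A_i$ by $A_i\oplus(-A_i)$. The dimension is now at most $2n$, the ranks are at most six, and every linear combination of the $A_i$ has a spectrum symmetric about zero.

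\begin{definition}
Consider a triple $(p,T,\Omega)$ with $p_i\in[0,1]$, $T_i\in[0,1/p_i^0]$ and $\Omega\succ0$. Put $s_i=p_iT_i$, and call $i$ \emph{live} if $0<p_i<1$. The triple is a \emph{state} if $s-\one\in U$, if $\Omega\succ\pm T_iA_i$ for all live $i$, and if
\begin{equation}\label{eq:state}
\Omega+\sum_i(s_i-1)A_i+\sum_{i\text{ live}}\cR(p_i,T_iA_i,\Omega)\preceq I.
\end{equation}
Its \emph{potential} is
\[
F=\sum_ip_i+\Theta(M)+\rho\tr\Omega^{-1},\qquad M=\sum_ip_i(1-p_i).
\]
Here $\Theta$ is the concave function with $\Theta(0)=0$ and $\Theta'(M)=\min\{1,2C_3n/M\}$.
\end{definition}

The absolute constants $\rho\ge256$ and $C_3$ are chosen at the end. The constants in Lemmas~\ref{lem:small} and~\ref{lem:count} do not depend on them.

By hypothesis, $(p^0,(1/p_i^0)_i,\Omega_+\oplus\Omega_-)$ is a state. Its potential is at most the bound claimed in Theorem~\ref{thm:linalg}. In every state, \eqref{eq:state} and the symmetry of the spectrum give
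\[
\Big\|\sum_i(s_i-1)A_i\Big\|\le1\qquad\text{and}\qquad\Omega\preceq2I.
\]
So it suffices to show that a state of minimum potential has $O(n)$ live indices.

A minimum exists. Along a minimizing sequence, $\Omega$ stays in a compact set of positive definite matrices, so we may pass to a limit. If $i$ is not live in the limit, its nonnegative reserve just drops out of \eqref{eq:state}. If $i$ is live in the limit, then \eqref{eq:state} bounds
\[
B(\Omega\mp B)^{-1}B=\Omega(\Omega\mp B)^{-1}\Omega-\Omega\mp B,\qquad B=T_iA_i,
\]
so the strict inequalities $\Omega\succ\pm B$ persist.

Fix a minimizing state and let $\delta=\Theta'(M)\in(0,1]$. For live $i$, write $c_{i\pm}=c_\pm(p_i)$ and
\[
X=\Omega^{-1},\qquad B_i=T_iX^{1/2}A_iX^{1/2},\qquad K_{i\pm}=B_i(I\mp B_i)^{-1}.
\]
Let $\cS(Y)=\sum_{i,\pm}c_{i\pm}K_{i\pm}YK_{i\pm}$, a self-adjoint operator on symmetric matrices.

We write nearby barriers as $\Omega^{1/2}Z\Omega^{1/2}$, so the last term of $F$ becomes $\rho\tr(XZ^{-1})$. After congruence, the left side of \eqref{eq:state} is a constant plus
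\begin{equation}\label{eq:normal}
Z+\sum_{i\text{ live}}\big[p_iB_i+\cR(p_i,B_i,Z)\big].
\end{equation}
The derivative of \eqref{eq:normal} in $Z$ at $Z=I$ is $1-\cS$. To \emph{shrink $i$ by $x$} is to replace $(p_i,T_i)$ by $(p_i/x,xT_i)$, where $p_i<x\le1$. This does not change $s$.

Our first lemma says that the barrier can be readjusted after any small move.

\begin{lemma}[Stability]\label{lem:stable}
The operator $\cS$ has norm less than one.
\end{lemma}

\begin{proof}
Since $\cS$ preserves positive semidefiniteness, $|\tr(Y\cS(Y))|\le\tr(|Y|\cS(|Y|))$. So the norm of $\cS$ is an eigenvalue with an eigenvector $Y\succeq0$. Suppose it is at least one, and take $Z=I+\tau Y$ for small $\tau>0$.

Expression \eqref{eq:normal} increases by at most $\tau(Y-\cS(Y))+c\tau^2\sum_iB_i^2\preceq c\tau^2\sum_iB_i^2$, where $c$ does not depend on $\tau$. By Lemma~\ref{lem:cap}, we can cancel this increase by shrinking every live index by $1-c'\tau^2$, for a large enough $c'$. The result is a state. Its potential has changed by $-\rho\tau\tr(XY)+O(\tau^2)<0$, a contradiction.
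\end{proof}

By the implicit function theorem, any small change in the live $p_i$ and $T_i$ can be offset by a smooth change in $Z$ that keeps \eqref{eq:normal} constant. Define
\[
P=(1-\cS)^{-1}(\rho X)=\sum_{j\ge0}\cS^j(\rho X),\qquad\text{so that}\qquad P\succeq\rho X\succeq\tfrac\rho2I,\quad\cS(P)\preceq P.
\]
For a matrix $B$ write $\widetilde B=P^{1/2}BP^{-1/2}$, and let $z_i=\|\widetilde B_i\|_F$. Note that $\|B_i\|\le z_i$, because $B_i$ is symmetric and similar to $\widetilde B_i$.

The second lemma uses first-order optimality to show that every live term is small.

\begin{lemma}[Live Terms]\label{lem:small}
Every live $i$ has $\tr(PB_i^2)\le8$ and $z_i^2\le16/\rho$. Moreover $\sum_ip_i(1-p_i)z_i^2=O(n)$.
\end{lemma}

\begin{proof}
Shrink $i$ by $x$ and readjust $Z$. At $x=1$ we have $dZ/dx=-(1-\cS)^{-1}(\partial_x\cR)$. By Lemma~\ref{lem:cap},
\[
\frac{dF}{dx}=\tr(P\,\partial_x\cR)-p_i\big(1+\delta(1-2p_i)\big)\ge\frac{p_i}4\tr(PB_i^2)-2p_i.
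\]
Minimality forces $dF/dx\le0$, which is the first claim. The second follows from $z_i^2\le\|P^{-1}\|\tr(PB_i^2)$.

In particular $z_i\le1/4$, so $\widetilde K_{i\pm}=\widetilde B_i(I\mp\widetilde B_i)^{-1}$ has Frobenius norm between $\frac45z_i$ and $\frac43z_i$. The third claim now follows from $c_{i+}+c_{i-}=p_i(1-p_i)$ and
\[
\sum_{i,\pm}c_{i\pm}\|\widetilde K_{i\pm}\|_F^2=\tr(P^{-1}\cS(P))\le2n.\qedhere
\]
\end{proof}

The third lemma uses second-order optimality. It is the step where no constant factor is lost.

\begin{lemma}[Counting]\label{lem:count}
There are absolute constants $C_1,C_2$ such that the set $\cI$ of live indices with $z_i^2\le\delta/C_1$ has size at most $C_2n/\delta$.
\end{lemma}

\begin{proof}
The vectors $h$ supported on $\cI$ with $(T_ih_i)_i\in U$ form a space of dimension $q\ge|\cI|-n$. For such an $h$, replace $p$ by $p+\tau h$ and keep $T$ fixed. Let $Z=I-\tau Y+\tau^2Z_2+O(\tau^3)$ be the readjusted barrier. This gives a state for all small $\tau$ of either sign.

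We expand \eqref{eq:normal} using $(I\mp B_i)^{-1}=I\pm K_{i\pm}$. Primes denote derivatives of $c_\pm$ at $p_i$. The coefficients of $\tau$ and $\tau^2$ give
\begin{align}
Y-\cS(Y)&=\sum_ih_iJ_i,\qquad\text{where }J_i=B_i+\sum_\pm c'_{i\pm}K_{i\pm}B_i,\label{eq:first}\\
\cS(Z_2)-Z_2&=\sum_{i,\pm}\Big[c_{i\pm}K_{i\pm}Y(I\pm K_{i\pm})YK_{i\pm}+h_ic'_{i\pm}K_{i\pm}YK_{i\pm}+\tfrac12h_i^2c''_{i\pm}K_{i\pm}B_i\Big].\notag
\end{align}
The coefficient of $\tau^2$ in $\rho\tr(XZ^{-1})$ is $\tr\big(P\,(1-\cS)(Y^2-Z_2)\big)$. By concavity we may replace $\Theta$ by its tangent line at $M$, and $\tau=0$ remains a minimum. The tangent line contributes $-\delta\sum h_i^2$ to the coefficient of $\tau^2$.

Give symmetric matrices the inner product $\ip{Y,Y'}_P=\tr(PYY')=\ip{P^{1/2}Y,P^{1/2}Y'}_F$. Minimality now says that
\begin{equation}\label{eq:second}
0\le\|Y\|_P^2+\cT(Y)+\sum_ih_i\ip{W_i,Y}_P-\sum_i(\omega_i+\delta)h_i^2,
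\end{equation}
where the quadratic form $\cT$, the symmetric matrices $W_i$ and the scalars $\omega_i$ are defined by
\begin{gather*}
\cT(Y)=\sum_{i,\pm}\pm c_{i\pm}\tr(PK_{i\pm}YK_{i\pm}YK_{i\pm}),\qquad
\ip{W_i,Y}_P=\sum_\pm c'_{i\pm}\tr(PK_{i\pm}YK_{i\pm}),\\
\omega_i=-\tfrac12\sum_\pm c''_{i\pm}\tr(PK_{i\pm}B_i)=\tr\Big(PB_i^2\big(I+3(1-2p_i)B_i\big)(I-B_i^2)^{-1}\Big).
\end{gather*}

\emph{A single index.} As $\|B_i\|\le1/4$ and $\tr(PB_i^2)\le8$, we have $0\le\omega_i\le16$. Also
\[
\|W_i\|_P\le\sum_\pm|c'_{i\pm}|\,\|\widetilde K_{i\pm}\|\,\|P^{1/2}K_{i\pm}\|_F=O(z_i).
\]
Next, $\|J_i\|_P^2+\ip{W_i,J_i}_P-\omega_i=\tr(P\varphi(B_i))$ for a scalar function $\varphi$. With $\vartheta=c'_{i+}+c'_{i-}=1-2p_i$, its expansion on $|b|\le1/4$ is
\[
\varphi(b)=(b^2+2\vartheta b^3)+\vartheta b^3-(b^2+3\vartheta b^3)+O(b^4)=O(b^4).
\]
So this trace is $O(z_i^2)$. For a large enough $C_1$ we conclude that
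\begin{equation}\label{eq:single}
\|J_i+W_i/2\|_P^2\le\omega_i+\delta/2\qquad\text{for all }i\in\cI.
\end{equation}

\emph{Summing over a basis.} By \eqref{eq:second}, the linear map $h\mapsto Y$ is injective. Choose a basis $h^1,\dots,h^q$ whose images $Y_1,\dots,Y_q$ are orthonormal for $\ip{\cdot,\cdot}_P$. Put $V_i=\sum_jh_i^jY_j$, so that $\|V_i\|_P^2=\sum_j(h_i^j)^2$.

For $\widehat Y=P^{1/2}Y$ and $K=K_{i\pm}$ we have
\[
\ip{Y,KYK}_P=\ip{\widehat Y,\widetilde K\widehat YK}_F,\qquad
\tr(PKYKYK)=\ip{\widehat Y,\widetilde K^T\widetilde K\widehat YK}_F.
\]
Both $K$ and $\widetilde K$ have rank at most six and norm $O(z_i)$. By \eqref{eq:nuclear} and Lemma~\ref{lem:small}, the sums $\sum_j\ip{Y_j,\cS(Y_j)}_P$ and $\sum_j\cT(Y_j)$ are therefore $O(n)$.

Pair \eqref{eq:first} with $Y_j$ and sum over $j$. Then sum \eqref{eq:second} over $j$. This yields
\[
q\le O(n)+\sum_{i\in\cI}\ip{J_i,V_i}_P,\qquad
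0\le q+O(n)+\sum_{i\in\cI}\Big[\ip{W_i,V_i}_P-(\omega_i+\delta)\|V_i\|_P^2\Big].
\]
Add twice the first inequality to the second, and maximize over each $V_i$. By \eqref{eq:single},
\[
|\cI|-n\le q\le O(n)+\sum_{i\in\cI}\frac{\|J_i+W_i/2\|_P^2}{\omega_i+\delta}\le O(n)+|\cI|\Big(1-\frac\delta{34}\Big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linalg}]
The indices in $\cI$ contribute at most $C_2n/\delta$ to $M$. By Lemma~\ref{lem:small}, the others contribute $O(C_1n/\delta)$. So $M\le C_3n/\delta$ for an absolute constant $C_3$, and this is the constant we use in $\Theta$.

If $\delta<1$, then $M=2C_3n/\delta$ by the definition of $\Theta$, a contradiction. So $\delta=1$. Taking $\rho=\max\{256,16C_1\}$ puts every live index in $\cI$. The support of $s$ thus has size at most $\sum_ip_i+C_2n\le F+C_2n$.
\end{proof}

\subsection{Barriers for Graphs}\label{sec:graph}

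It remains to prove Proposition~\ref{prop:graph}. We will choose a large constant $C_4\ge1$, and then a large constant $C_5\ge4$. Put $t=C_5\epsilon$. We take $\epsilon$ small enough that, in particular,
\[
t\le1/8,\qquad t^2\le\epsilon,\qquad C_4\epsilon\le1.
\]
Until the final count, the constants in $O(\cdot)$ do not depend on $C_4$ or $C_5$.

The first step divides each edge between its endpoints and truncates heavy edges. Given numbers $\zeta_u>0$, let $\pi_{uv}$ be the point of $[\frac14,\frac34]$ nearest to $\zeta_u/(\zeta_u+\zeta_v)$. Then $\pi_{uv}+\pi_{vu}=1$. For $e=uv$ define
\[
\sigma_e=\max\Big\{\frac{\zeta_u}{\pi_{uv}},\frac{\zeta_v}{\pi_{vu}}\Big\}=\max\Big\{\zeta_u+\zeta_v,\ \frac43\zeta_u,\ \frac43\zeta_v\Big\},\qquad
\bar w_e=\min\Big\{w_e,\frac{2\epsilon^2}{\sigma_e}\Big\},\qquad\beta_e=\bar w_e\sigma_e.
\]

\begin{lemma}[Balancing]\label{lem:balance}
The $\zeta_u$ can be chosen so that for every $u$,
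\begin{equation}\label{eq:balance}
\zeta_u\sum_v\bar w_{uv}(\pi_{uv}+t\pi_{vu})=1.
\end{equation}
For this choice, $\sum_e\beta_e\le2n/(1+t)$.
\end{lemma}

\begin{proof}
Call the left side $f_u(\zeta)$. It is continuous, and nonincreasing in $\zeta_v$ for $v\ne u$. The set of $\zeta$ with $\zeta_u\ge1/\max_vd_v$ and $f_u(\zeta)\le1$ for all $u$ is closed and nonempty.

This set is also bounded. If $\zeta_u$ is the largest coordinate, then $f_u\ge\sum_v\min\{w_{uv}\zeta_u/2,\epsilon^2/2\}$. Since $u$ has more than $2/\epsilon^2$ neighbors, this exceeds one when $\zeta_u$ is large. Take a point of the set that maximizes $\sum\zeta_u$. It satisfies \eqref{eq:balance}, since if $f_u<1$ we could increase $\zeta_u$.

Now sum \eqref{eq:balance} over $u$. The edge $e=uv$ contributes $\bar w_e$ times
\[
(1-t)(\pi_{uv}\zeta_u+\pi_{vu}\zeta_v)+t(\zeta_u+\zeta_v).
\]
If $\sigma_e=\zeta_u+\zeta_v$, this is at least $(1-t)\sigma_e/2+t\sigma_e$. Otherwise it is at least $\frac9{16}\sigma_e$. In both cases it is at least $(1+t)\sigma_e/2$.
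\end{proof}

For the rest of this subsection, $w_e$ means $\bar w_e$, and $L$ and $d_u$ refer to these weights. We will exclude from $E'$ every edge whose weight was changed. We have $L\preceq L_G$, $\beta_e\le2\epsilon^2$ and $1\le\zeta_ud_u\le4$. Define $\Gamma=\sum_e\beta_e^2$ and, for $e=uv$,
\[
\mu_u=\frac{\sum_vw_{uv}\pi_{uv}\e_v}{\sum_vw_{uv}\pi_{uv}},\qquad
\xi_u=\e_u-\mu_u,\qquad\eta_{uv}=\e_v-\mu_u,\qquad r_e=\mu_u-\mu_v.
\]
The last three vectors lie in $\im L$, and $\mu_u(v)\le4w_{uv}/d_u\le4w_{uv}\zeta_u$. They are related by
\[
\eta_{uv}=\xi_v-r_e,\qquad\eta_{vu}=\xi_u+r_e,\qquad b_e=\xi_u-\xi_v+r_e=\eta_{vu}-\eta_{uv}-r_e.
\]
Expanding gives
\begin{equation}\label{eq:Q}
Q_e:=b_eb_e^T-\xi_u\xi_u^T-\xi_v\xi_v^T=-\eta_{uv}\eta_{vu}^T-\eta_{vu}\eta_{uv}^T-r_er_e^T.
\end{equation}
Since $\e_u-\e_v=\xi_u-\eta_{uv}$ and $\sum_vw_{uv}\pi_{uv}\eta_{uv}=0$, we also have
\begin{equation}\label{eq:split}
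L=\sum_{(u,v)}w_{uv}\pi_{uv}\big(\xi_u\xi_u^T+\eta_{uv}\eta_{uv}^T\big).
\end{equation}
As $\pi_{uv}\ge1/4$, it follows that
\begin{equation}\label{eq:crude}
\sum_ud_u\xi_u\xi_u^T+\sum_{(u,v)}w_{uv}\eta_{uv}\eta_{uv}^T\preceq4L,\qquad\sum_ew_er_er_e^T\preceq4L.
\end{equation}

Fix a sign $\varsigma$. We allot to the edge $e=uv$ the budget $w_e\Psi_e$, where
\[
\Psi_e=(1-t)\big(\pi_{uv}\eta_{uv}\eta_{uv}^T+\pi_{vu}\eta_{vu}\eta_{vu}^T\big)-\varsigma\epsilon\frac{\zeta_u\zeta_v}{\sigma_e^2}\big(\eta_{uv}\eta_{vu}^T+\eta_{vu}\eta_{uv}^T\big)+\frac t{16}r_er_e^T\ \succeq\ 0.
\]
The barrier is what remains: $\Omega=L-\sum_ew_e\Psi_e$. By \eqref{eq:split}, \eqref{eq:crude} and $\zeta_u\zeta_v\le\sigma_e^2/4$,
\[
\Omega\succeq(t-\epsilon-t/4)L\succeq\tfrac t2L.
\]

The next lemma says that, on average, $r_e$ is negligible and $\Omega^{-1}\xi_u$ behaves like $\zeta_u\e_u$.

\begin{lemma}[Remainders]\label{lem:rem}
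Let $y_u=\xi_u-\zeta_u\Omega\e_u$. Then $\sum_ew_e\dn{r_e}^2=O(\Gamma)$ and $\sum_ud_u\dn{y_u}^2=O(\Gamma)$.
\end{lemma}

\begin{proof}
Let $\hat\e_v=L\e_v/d_v$. For $y\in\im L$ we have $\dn{y-\hat\e_v}^2=\dn y^2+(1-2y(v))/d_v$. Here $\xi_v(v)=1$ and $\eta_{uv}(v)=1-\mu_u(v)$. Taking the trace of \eqref{eq:split} against $L^+$, and using $\sum_{(u,v)}w_{uv}/d_v=n$, we get
\[
\sum_{(u,v)}w_{uv}\Big(\pi_{vu}\dn{\xi_v-\hat\e_v}^2+\pi_{uv}\dn{\eta_{uv}-\hat\e_v}^2\Big)
\le2\sum_{(u,v)}\frac{w_{uv}\mu_u(v)}{d_v}\le8\sum_{(u,v)}w_{uv}^2\zeta_u\zeta_v\le4\Gamma.
\]
The first claim follows, since $r_e=(\xi_v-\hat\e_v)-(\eta_{uv}-\hat\e_v)$.

For the second, write $\Omega=\sum_ew_eV_eM_eV_e^T$, where $V_e$ has columns $\xi_u,\xi_v,r_e$. The $3\times3$ matrix $M_e$ represents $b_eb_e^T-\Psi_e$. Its entries are $O(1)$, and its first two diagonal entries are $\pi_{uv}+t\pi_{vu}$ and $\pi_{vu}+t\pi_{uv}$. For a vertex $x$,
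\[
V_e^T\e_x=(\one_{x=u},\one_{x=v},0)^T+O\big(\mu_u(x)+\mu_v(x)\big).
\]
By \eqref{eq:frame} and \eqref{eq:crude}, the error terms contribute to $\Omega\e_x$ a vector of squared norm
\[
O\Big(\sum_ud_u\mu_u(x)^2\Big)=O\Big(\sum_uw_{ux}^2\zeta_u\Big).
\]
By \eqref{eq:balance}, the main terms contribute $\xi_x/\zeta_x+\sum_vO(w_{xv})\xi_v+\sum_{e\ni x}O(w_e)r_e$. The first sum has squared norm $O(\sum_vw_{xv}^2\zeta_v)$, again by \eqref{eq:frame}. The second has squared norm $O(d_x\sum_{e\ni x}w_e\dn{r_e}^2)$, by Cauchy--Schwarz. Since $d_x\zeta_x\le4$,
\[
d_x\dn{y_x}^2=O\Big(\sum_{e\ni x}\big(\beta_e^2+w_e\dn{r_e}^2\big)\Big).
\]
Now sum over $x$.
\end{proof}

We measure the failure of these approximations at $e=uv$ by
\[
\nu_e^2=\beta_e+\max_\varsigma\frac{\dn{y_u}^2+\dn{y_v}^2+\dn{r_e}^2}{\sigma_e},\qquad\ell_e=t^2+\frac{\nu_e^2}{t^2}.
\]
By Lemma~\ref{lem:rem},
\begin{equation}\label{eq:ellsum}
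\sum_e\beta_e\ell_e\le t^2\sum_e\beta_e+O(\Gamma/t^2).
\end{equation}

For a fixed edge we drop the subscript $e$ and write $\ip{a,a'}=a^T\Omega^{-1}a'/\sigma$ and $|a|^2=\ip{a,a}$. We claim that
\begin{equation}\label{eq:gram}
|\eta_{vu}|^2=\frac{\zeta_u}\sigma+O(\ell),\quad|\eta_{uv}|^2=\frac{\zeta_v}\sigma+O(\ell),\quad\ip{\eta_{uv},\eta_{vu}}=O(\ell),\quad|r|^2=O(t\ell).
\end{equation}
The last bound follows from $\Omega\succeq\frac t2L$. For the others, write $\eta_{vu}=\zeta_u\Omega\e_u+y'$ and $\eta_{uv}=\zeta_v\Omega\e_v+y''$, where $y'=y_u+r$ and $y''=y_v-r$. Then
\begin{align*}
\sigma|\eta_{vu}|^2&=\zeta_u(1-\mu_v(u))+\zeta_uy'(u)+y'^T\Omega^{-1}y',\\
\sigma\ip{\eta_{vu},\eta_{uv}}&=\zeta_vy'(v)+y'^T\Omega^{-1}y'',
\end{align*}
and $|\eta_{uv}|^2$ is symmetric to the first line. We have $\dn{y'},\dn{y''}=O(\sqrt\sigma\,\nu)$ and $\zeta_u\sqrt{d_u},\zeta_v\sqrt{d_v}\le2\sqrt\sigma$. So the errors are $\sigma\cdot O(\beta+\nu+\nu^2/t)=O(\sigma\ell)$, which proves \eqref{eq:gram}.

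We can now specify the probabilities. Let
\[
\theta_e=\frac{1-t}{1+C_4\ell_e},\qquad a_e=\frac{\beta_e}{\epsilon^2\theta_e},\qquad E'=\{e:a_e<2\},\qquad p_e=\frac{a_e}{1+a_e}.
\]
A truncated edge has $\beta_e=2\epsilon^2$, so it is not in $E'$. Recall that $A_e=w_eQ_e/\epsilon$.

\begin{lemma}[Budgets]\label{lem:budget}
If $C_4$ is large enough, then every $e\in E'$ satisfies $\Omega\succ\pm A_e/p_e$ and $\cR(p_e,\varsigma A_e/p_e,\Omega)\preceq w_e\Psi_e$.
\end{lemma}

\begin{proof}
Let $B=\varsigma A_e/p=\varsigma(1+a)\epsilon\theta Q/\sigma$. Note that $\theta(1+\ell)\le1$. By \eqref{eq:Q} and \eqref{eq:gram}, $\|\Omega^{-1/2}B\Omega^{-1/2}\|=O(\epsilon)$, which gives the first claim.

Fix a vector $f$, and put
\[
x=\eta_{uv}^Tf,\qquad x'=\eta_{vu}^Tf,\qquad x''=r^Tf,\qquad g=Qf=-x\eta_{vu}-x'\eta_{uv}-x''r.
\]
We have $p(1-p)=a/(1+a)^2$ and $(1-2p)(1+a)=1-a$. So \eqref{eq:scalar} gives
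\begin{equation}\label{eq:taylor}
\frac{f^T\cR f}w\le\theta\big(1+O(\epsilon^2)\big)|g|^2-\varsigma\epsilon\theta^2(1-a)\Big(2\ip{g,\eta_{uv}}\ip{g,\eta_{vu}}+\ip{g,r}^2\Big).
\end{equation}
Let $\alpha=\sqrt{x^2+x'^2}$, $\gamma=\sqrt t\,|x''|$, and $\Delta=\ell\alpha^2+\sqrt{\ell(1+\ell)}\,\alpha\gamma+\ell\gamma^2$. By \eqref{eq:gram} we have $|x''r|=O(\sqrt\ell\,\gamma)$, and
\begin{align*}
|g|^2&=\frac{\zeta_ux^2+\zeta_vx'^2}\sigma+O(\Delta)\ \le\ \pi_{uv}x^2+\pi_{vu}x'^2+O(\Delta),\\
2\ip{g,\eta_{uv}}\ip{g,\eta_{vu}}+\ip{g,r}^2&=2\frac{\zeta_u\zeta_v}{\sigma^2}xx'+O\big((1+\ell)\Delta\big).
\end{align*}
Since $\epsilon^2\le\ell$ and $|1-a|\le1$, the right side of \eqref{eq:taylor} is at most
\[
\theta\big(\pi_{uv}x^2+\pi_{vu}x'^2\big)-2\varsigma\epsilon\,\theta^2(1-a)\frac{\zeta_u\zeta_v}{\sigma^2}xx'+O(\theta\Delta).
\]

We compare this with $f^T\Psi_ef$. For the first terms, $1-t-\theta=C_4\theta\ell$. For the terms in $xx'$,
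\[
\epsilon\,|1-\theta^2(1-a)|\le2\epsilon t+2C_4\epsilon\,\theta\ell+\theta\beta/\epsilon=O(\theta\ell).
\]
Here we used $\theta\ell\ge\frac7{16}t^2$, $C_4\epsilon\le1$ and $\ell\ge\beta/t^2\ge\beta/\epsilon$. Finally, with $\alpha_1=\sqrt{\theta\ell}\,\alpha$ we have $\theta\Delta\le\alpha_1^2+\alpha_1\gamma+\gamma^2/C_4$. Altogether,
\[
f^T\Psi_ef-\frac{f^T\cR f}w\ \ge\ \frac{C_4}4\alpha_1^2+\frac{\gamma^2}{16}-O\Big(\alpha_1^2+\alpha_1\gamma+\frac{\gamma^2}{C_4}\Big),
\]
which is nonnegative for large $C_4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:graph}]
Lemma~\ref{lem:budget} and $\Psi_e\succeq0$ give the required matrix inequalities. By \eqref{eq:gram}, \eqref{eq:ellsum} and $\Gamma\le4\epsilon^2n$,
\[
\tr(L\Omega^{-1})=\sum_ew_eb_e^T\Omega^{-1}b_e=O\Big(\sum_e\beta_e(1+\ell_e)\Big)=O(n).
\]

It remains to count edges. Note that $\beta_e/\epsilon^2\le\min\{a_e,2\}$. An edge of $E'$ costs $p_e\le a_e-a_e^2/3$, and any other edge costs $1\le a_e-1$. In both cases the cost is at most $a_e-\beta_e^2/(4\epsilon^4)$. By Lemma~\ref{lem:balance} and \eqref{eq:ellsum}, the total is at most
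\[
\frac{2n(1+C_4t^2)}{\epsilon^2(1-t^2)}+O\Big(\frac{C_4\Gamma}{C_5^2\epsilon^4}\Big)-\frac\Gamma{4\epsilon^4}.
\]
Choose $C_5$ so that the last term absorbs the middle one. Since $t=C_5\epsilon$, what remains is $2n/\epsilon^2+O(n)$.
\end{proof}

\section{Graphs Without Ramanujan Sparsifiers}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. Besides the local test functions of the Alon--Boppana bound, we use global ones whose gradients look like independent signs. These come from the $\mathbb Z_2$-homology cover, whose cuts were used for another purpose in \cite{AGS}. Asymptotic notation refers to $D\to\infty$. The parameters $k$ and $g$ are taken sufficiently large in terms of $D$.

Let $(V_0,E_0)$ be a $k$-regular graph of girth at least $g$; such graphs exist by \cite{ES}. Form a cover on $V_0\times\{\pm1\}^{E_0}$ in which each edge $e_0=ab$ joins $(a,x)$ to $(b,x')$ whenever $x$ and $x'$ differ exactly in coordinate $e_0$. Let $G$ be a component of this cover, scaled so that each edge has weight $1/k$. It has two properties.
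\begin{enumerate}
\item[(a)] If $f$ is supported in a ball of radius less than $g/2-1$, then $|f^TL_Gf-\|f\|^2|\le2\|f\|^2/\sqrt k$. This is because the ball induces a tree.
\item[(b)] Let $\psi(a,x)=\frac12\sum_{e_0}\vartheta_{e_0}x_{e_0}$, with independent uniform signs $\vartheta_{e_0}$. Then each $\chi_e=b_e^T\psi$ is $\pm1$. Distinct edges at distance less than $g/2-2$ cover distinct edges of $E_0$, so they satisfy $\E\,\chi_e\chi_{e'}=0$.
\end{enumerate}

Let $H$ be a reweighted subgraph with at most $Dn/2$ edges, weights $w_e$, weighted degrees $d_v$ and combinatorial degrees $k_v$. Write $\E_v$ for the average over vertices, and scale $H$ so that $\E_vd_v=D$. Suppose that $\lambda_-L_G\preceq L_H\preceq\lambda_+L_G$ with $\lambda_+/\lambda_-=\kappa$. We may assume $\kappa\le\kappa_D+D^{-3/2}$. Then $\lambda_-\le d_v\le\lambda_+$ for all $v$, and $\lambda_+-\lambda_-\le(4+o(1))\sqrt D$.

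Let $\widetilde L$ be the Laplacian of the universal cover of $H$, and put
\[
m_+=\lambda_+-D+\tfrac1D,\quad m_-=D-\lambda_-+\tfrac1D,\qquad M_+=(D+m_+)I-\widetilde L,\quad M_-=\widetilde L-(D-m_-)I.
\]
Quantities invariant under deck transformations are regarded as functions on $H$.

\begin{lemma}\label{lem:test}
We have $M_\pm\succeq\frac1{2D}I$ and
\[
\frac1n\sum_{e\in H}w_e^2\,b_e^TM_+^{-1}b_e\le\frac{m_+}2+o(1).
\]
\end{lemma}

\begin{proof}
Root the cover and let $R=\lceil8D^2\rceil$. Cut all edges at the depths in a random residue class modulo $R$. Each piece projects injectively into a ball of radius $R$ in $G$. By (a), a function on one piece has Rayleigh quotient within $\frac1{4D}$ of $[\lambda_-,\lambda_+]$. Splitting a function $f$ into its pieces changes $f^T\widetilde Lf$ by at most $\lambda_+\|f\|^2/R\le\|f\|^2/(4D)$ in expectation. This proves the first claim.

Let $q$ be a polynomial that approximates $1/(D+m_+-x)$ on $[\lambda_--\frac1{2D},\lambda_++\frac1{2D}]$. Its degree can be bounded in terms of $D$ and the accuracy. Put $\phi_e=w_eq(L_H)b_e$, which is supported near $e$. Let $f=\psi+\sum_{e\in H}\chi_e\phi_e$ and $\lambda=D+m_+$. By (b), for large $g$,
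\[
0\le\E f^T(\lambda L_G-L_H)f=\frac{m_+n}2+\sum_{e\in H}\Big[\Big(\frac{2\lambda}k-2w_e\Big)b_e^T\phi_e+\phi_e^T(\lambda L_G-L_H)\phi_e\Big].
\]
The quantities $b_e^T\phi_e$, $\|\phi_e\|$ and $\phi_e^TL_H\phi_e$ may be computed in the cover. Take $q$ accurate enough, and then $k$ and $g$ large enough. By (a), each bracket is then within $D^{-2}$ of $-w_e^2b_e^TM_+^{-1}b_e$. There are at most $Dn/2$ brackets.
\end{proof}

We next recall the standard identities for the inverse of a matrix on a tree. Let $M$ be $M_+$ or $M_-$. Put $a_v=1/(M^{-1})_{vv}$, and $h_e=-M_{uv}(M^{-1})_{uv}$ for $e=uv$. Since the cover is a tree, the Schur complement of $M$ onto $\{u,v\}$ has off-diagonal entry $M_{uv}$. Inverting this $2\times2$ matrix, and reading off the diagonal of $MM^{-1}=I$, gives
\begin{equation}\label{eq:tree}
h_e\ge0,\qquad h_e(1+h_e)=\frac{w_e^2}{a_ua_v},\qquad M_{vv}=a_v\Big(1+\sum_{e\ni v}h_e\Big).
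\end{equation}
Averaging the last identity over $v$, we get
\[
m_\pm=\bar a+S,\qquad\text{where}\quad\bar a=\E_va_v,\quad S=\frac1n\sum_{e=uv}h_e(a_u+a_v).
\]

By Cauchy--Schwarz,
\[
(a_u+a_v)(2h_e+1)=(a_u+a_v)\sqrt{1+\frac{4w_e^2}{a_ua_v}}\ \ge\ \sqrt{a_u^2+4w_e^2}+\sqrt{a_v^2+4w_e^2}.
\]
Summing over edges and applying the triangle inequality at each vertex gives $S\ge\E_vS_v$, where $S_v=\frac12\big(\sqrt{k_v^2a_v^2+4d_v^2}-k_va_v\big)$. We have $k_va_vS_v=d_v^2-S_v^2$. So for $0<\theta\le1$,
\begin{equation}\label{eq:AB}
\theta a_v+S_v=\frac{\theta d_v^2}{k_vS_v}+\Big(1-\frac\theta{k_v}\Big)S_v\ \ge\ \sqrt\theta\,\Lambda_v,\qquad\Lambda_v:=\frac{2d_v\sqrt{k_v-1}}{k_v}.
\end{equation}
In particular $m_\pm\ge\Lambda:=\E_v\Lambda_v$.

Our assumption on $\kappa$ forces $H$ to be nearly regular, and this gives sharp estimates.

\begin{lemma}\label{lem:regular}
We have $\Lambda^2\ge4(D-1)-o(1)$ and, for either sign, $\frac2n\sum_ew_eh_e\ge1-o(1)$.
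\end{lemma}

\begin{proof}
The $2\times2$ principal submatrix of $\widetilde L$ at $e$ has eigenvalues at least $2w_e$ apart. So $w_e=O(\sqrt D)$, and $k_v\to\infty$ uniformly in $v$. Hence $\Lambda_v=(2+o(1))D/\sqrt{k_v}$. Since $\E_vk_v\le D$, Jensen's inequality gives $\Lambda\ge(2-o(1))\sqrt D$. But $m_++m_-\le(4+o(1))\sqrt D$. So $m_+$, $m_-$ and $\Lambda$ all equal $(2+o(1))\sqrt D$.

By strict convexity, all but $o(n)$ vertices have $k_v=(1+o(1))D$. The nonnegative quantity $a_v+S_v-\Lambda_v$ has mean $o(\sqrt D)$. So all but $o(n)$ vertices also have $a_v+S_v=(2+o(1))\sqrt D$ and $a_vS_v=(1+o(1))D$, and hence $a_v=(1+o(1))\sqrt D$, for both signs. Call these vertices typical.

The other vertices have total weighted degree $o(Dn)$. So all but $o(n)$ typical vertices $v$ send weight $(1-o(1))D$ to typical neighbors, along at most $(1+o(1))D$ edges. On these edges, \eqref{eq:tree} gives $h_e\ge h(w_e)$, where
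\[
h(w)=\tfrac12\Big(\sqrt{1+4w^2/D'}-1\Big),\qquad D'=(1+o(1))D.
\]
Both $h(w)$ and $wh(w)$ are convex and increasing, and vanish at $0$. By Jensen's inequality, $\sum_{e\ni v}h_e$ and $\sum_{e\ni v}w_eh_e$ are at least $1-o(1)$ at each such $v$. This proves the second claim.

By \eqref{eq:tree}, these vertices also satisfy $(M_\pm)_{vv}=m_\pm\mp(d_v-D)\ge(2-o(1))\sqrt D$ for both signs. Therefore $d_v-D=o(\sqrt D)$ at these vertices. Since $d_v-D=O(\sqrt D)$ everywhere, $\E_v(d_v-D)^2=o(D)$. It follows that $\E_vd_v^{2/3}=D^{2/3}(1-o(1/D))$. By H\"older's inequality,
\[
\Lambda^2\ge\frac{4\,(\E_vd_v^{2/3})^3}{\E_v\,[k_v^2/(k_v-1)]}\ge\frac{4D^2(1-o(1/D))}{D+1+o(1)}=4(D-1)-o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We already know that $m_-\ge\Lambda\ge2\sqrt{D-1}-o(D^{-1/2})$. Now take $M=M_+$, so that $(M^{-1})_{uv}=-h_e/w_e$. By \eqref{eq:tree},
\[
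w_e^2\,b_e^TM_+^{-1}b_e=h_e(1+h_e)(a_u+a_v)+2w_eh_e.
\]
Lemmas~\ref{lem:test} and~\ref{lem:regular} then give $S+1\le(\bar a+S)/2+o(1)$. That is, $\bar a-S\ge2-o(1)$.

Averaging \eqref{eq:AB} with $\theta=S/\bar a$ gives $4\bar aS\ge\Lambda^2$. Hence
\[
m_+^2=(\bar a-S)^2+4\bar aS\ge4D-o(1).
\]
We conclude that
\[
\kappa=\frac{D+m_+-1/D}{D-m_-+1/D}\ge\frac{D+2\sqrt D}{D-2\sqrt{D-1}}-o(D^{-3/2})=\kappa_D+(1-o(1))D^{-3/2}.\qedhere
\]
\end{proof}

\section{Conclusion}

We close with the gap that remains between our two theorems.

The logarithm in Theorem~\ref{thm:main} enters only through the function $\Theta$ in the proof of Theorem~\ref{thm:linalg}. Proposition~\ref{prop:graph} loses just $O(n)$ edges. If the term $n\log(2+N/n)$ in Theorem~\ref{thm:linalg} could be replaced by $n$, it would follow that $D^*(\epsilon)=4/\epsilon^2+O(1)$. By Theorem~\ref{thm:lower}, the excess over the Ramanujan degree would then be $\Theta(1)$. We have not been able to prove this.

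It would also be useful to have an algorithm. Our proof uses only local optimality conditions, which suggests that a descent method like those of \cite{EJ,Kat} could find these sparsifiers in polynomial time. We have not carried out the quantitative estimates that this would require.

\begin{thebibliography}{99}\small

\bibitem{ALO} Z. Allen-Zhu, Z. Liao and L. Orecchia. Spectral sparsification and regret minimization beyond matrix multiplicative updates. STOC 2015.

\bibitem{AGS} G. Arzhantseva, E. Guentner and J. \v Spakula. Coarse non-amenability and coarse embeddings. \emph{Geom. Funct. Anal.} 22, 2012.

\bibitem{BSS} J. Batson, D. A. Spielman and N. Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.} 41, 2012. arXiv:0808.0163.

\bibitem{BK} A. Bencz\'ur and D. Karger. Approximating $s$-$t$ minimum cuts in $\widetilde O(n^2)$ time. STOC 1996.

\bibitem{CST} A. Chen, J. Shi and L. Trevisan. Cut sparsification of the clique beyond the Ramanujan bound: a separation of cut versus spectral sparsification. arXiv:2008.05648.

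\bibitem{ES} P. Erd\H os and H. Sachs. Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl. \emph{Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg} 12, 1963.

\bibitem{EJ} E. Ezeunala and H. Jiang. Kadison--Singer in deterministic polynomial time. arXiv:2609.17266.

\bibitem{Kat} T. Kathuria. A walk from free probability to matrix discrepancy II: Weaver's problem and the Kadison--Singer conjecture. arXiv:2609.18913.

\bibitem{LWZ} L. C. Lau, R. Wang and H. Zhou. Spectral sparsification by deterministic discrepancy walk. SOSA 2025.

\bibitem{LS} Y. T. Lee and H. Sun. An SDP-based algorithm for linear-sized spectral sparsification. STOC 2017.

\bibitem{Leh} F. Lehner. Computing norms of free operators with matrix coefficients. \emph{Amer. J. Math.} 121, 1999.

\bibitem{LPS} A. Lubotzky, R. Phillips and P. Sarnak. Ramanujan graphs. \emph{Combinatorica} 8, 1988.

\bibitem{Mar} G. A. Margulis. Explicit group-theoretical constructions of combinatorial schemes and their application to the design of expanders and concentrators. \emph{Probl. Inf. Transm.} 24, 1988.

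\bibitem{RR} V. Reis and T. Rothvoss. Linear size sparsifier and the geometry of the operator norm ball. SODA 2020.

\bibitem{SS} D. A. Spielman and N. Srivastava. Graph sparsification by effective resistances. \emph{SIAM J. Comput.} 40, 2011.

\bibitem{ST} D. A. Spielman and S.-H. Teng. Spectral sparsification of graphs. \emph{SIAM J. Comput.} 40, 2011.

\bibitem{SrT} N. Srivastava and L. Trevisan. An Alon--Boppana type bound for weighted graphs and lowerbounds for spectral sparsification. SODA 2018. arXiv:1707.06364.

\end{thebibliography}

\end{document}
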